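# Background-Dependent Wick Ordering and Quantum Order by Disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** Spin-wave theory makes two predictions for a lattice of large quantum spins. The ground state energy should be the classical energy plus the zero-point energy of the linearized motion. Among degenerate classical ground states, those of least zero-point energy should be selected. We prove both statements in the thermodynamic limit, for every translation invariant interaction of finite range and with no assumption on the set of classical ground states. As in Fedosov quantization of field theories, to each classical background we attach a pure 2-point function of the linearized theory, and we control its dependence on the background. For reflection positive models we deduce long-range order. In particular, the compass model on $\mathbb Z^2$ and the 120° model on $\mathbb Z^3$ are ordered at zero temperature for all sufficiently large spins.

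## Introduction

A quantum spin of large magnitude $S$ behaves approximately like a classical unit vector. Lieb [18] made this precise: for bilinear interactions, the ground state energy per site is $S^2e_0+O(S)$, uniformly in the volume, where $e_0$ is the classical minimum. Much of the physics lies in the term of order $S$. Since Anderson [2], this term has been computed by *spin-wave theory*. One picks a classical ground state, linearizes the equations of motion around it, and adds up the zero-point energies of the resulting oscillators.

In frustrated magnets the first step is ambiguous, because there is a continuum of classical ground states which are not related by symmetries. Shender [21] and Henley [15] argued that the quantum system chooses those with the lowest zero-point energy. This mechanism, *quantum order by disorder*, is the standard explanation of order in many magnetic and orbital models [7, 20].

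The rigorous results closest to these predictions are the following.

- For a fixed finite number of spins, they follow from inequalities of Melin type [19], proved in this setting by Deleporte [11]. Those estimates are not uniform in the number of spins.
- In infinite volume, spin-wave theory at large $S$ has been justified for the ferromagnet [9, 10], whose ground state is a product state.
- Selection by quantum fluctuations is known for small perturbations of discrete classical systems [17].
- Biskup, Chayes and Starr [4], building on the classical theory [3], proved order in the quantum compass and 120° models at large $S$. In our normalization they need temperatures $T\gg S^{3/2}$, where the selection is thermal. Their method does not reach the ground state.

We know of no earlier proof of the two predictions in the thermodynamic limit, nor of ground state order in these two models. In this work we supply such proofs.

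We share one idea with Collini's extension [8] of Fedosov quantization [12] to an infinite-dimensional phase space. There, no classical background is preferred. Every background $\phi$ carries the Wick algebra of the linearized theory, defined by a pure 2-point function $\omega_\phi$. The analytic work consists in controlling the dependence of $\omega_\phi$ on $\phi$, and different admissible assignments $\phi\mapsto\omega_\phi$ give equivalent quantizations. We too let the 2-point function vary, and adapt it to the Hamiltonian, at all backgrounds simultaneously.

The construction in [8] is formal in $\hbar$, whereas we need inequalities between operators. Three difficulties arise.

1. The classical ground states need not form a manifold, and we do not know in advance which of them matter. There is no fixed background to expand around.
2. The natural 2-point function depends non-locally on the background and is singular at zero modes. Cutting the system into boxes costs $O(S^2)$ per boundary site, which exceeds the effect we want to see.
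3. An estimate of the energy density does not by itself control distant correlations.

We deal with them as follows.

1. We define the annihilation operators of the linearized theory as functions on the classical phase space, with coefficients depending on the background, and quantize these functions.
2. We use the regularized Hessian of a box whose surrounding spins are frozen. Only the spin waves are cut, so the cost is $O(S)$ per boundary site.
3. An exponential weight changes the energy of an eigenvector by $O(1)$ per site, whereas a wrong classical state costs an amount of order $S$. This gives the large deviation bound needed for a Peierls argument.

Chapter 1 introduces the setting and states the main results, Theorems 4 and 5. They are proved in Chapters 2 and 3. Chapter 4 treats four models. An elementary inequality is deferred to the Appendix.

## 1. Spin waves over a classical ground state

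### 1.1 Quantization of the spin system

The phase space is $X=(\mathbb S^2)^{\mathbb Z^d}$, with translations $\tau_x$. A function on $X$ is *local* if it depends on finitely many spins. We fix a smooth real local function $h$ whose support has diameter at most $r$ in the maximum norm. The classical Hamiltonian is the formal sum $\mathcal H=\sum_x\tau_xh$. Allowing several spins per site would only change the notation.

For finite $\Lambda\subset\mathbb Z^d$, put $T_\Lambda=\bigoplus_{x\in\Lambda}T_{\sigma_x}\mathbb S^2$. Let $\Omega$ act on the summand at $x$ by $v\mapsto v\times\sigma_x$. Then $\Omega^T=-\Omega$ and $\Omega^2=-1$, and the Poisson bracket is $\nabla f\cdot\Omega\nabla g$. The operator
$$\omega_0=\tfrac12(1+i\Omega)$$
and its complex conjugate $\bar\omega_0$ are orthogonal projections. The dot product is always bilinear.

Set $\hbar=(S+1)^{-1}$. Let $|\sigma\rangle$ be the spin-$S$ coherent states, and normalize the invariant measure $d\sigma$ so that their projections integrate to $1$. For local $f$, define
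$$Q(f)=\int f(\sigma)\,|\sigma\rangle\langle\sigma|\,d\sigma .$$
The map $Q$ is positive and unital, and $Q(\sigma_x)=\hbar\,\mathbf S_x$, see [18]. It is the Toeplitz quantization of a product of spheres. By [5, 16], for smooth local $f,g$,
$$Q(f)Q(g)=Q\big(fg-\hbar\,\nabla f\cdot\bar\omega_0\nabla g\big)+O(\hbar^2)\tag{1}$$
in operator norm, with a constant depending on $f$ and $g$. The coefficient of $\hbar$ can be checked against the spin commutation relations and $\mathbf S^2=S(S+1)$.

The quantum Hamiltonian is
$$H=\hbar^{-2}\sum_xQ(\tau_xh).$$
If $h$ is a sum of terms bilinear in two different spins, then $H$ is simply $\mathcal H$ with $\sigma_x$ replaced by $\mathbf S_x$.

Every state $\rho$ defines a probability measure on $X$, its *Husimi measure*, by $\nu_\rho(f)=\rho(Q(f))$. Let $e_S$ be the minimum of $\nu_\rho(h)$ over translation invariant states. Then $\hbar^{-2}e_S$ is the limit of the ground state energy per site on large tori [6, Sec. 6.2].

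**Definition 1.** Let $e_0$ be the minimum of $\mu(h)$ over translation invariant probability measures $\mu$ on $X$, and let $\mathcal G$ be the set of minimizers. For finite $\Lambda$, let $\gamma_\Lambda(\sigma)\ge0$ be the largest amount by which $\mathcal H(\sigma)$ can be lowered by changing the spins in $\Lambda$.

The function $\gamma_\Lambda$ is local and continuous.

**Lemma 2.** *If $\Lambda$ is a cube of side $\ell$ and $\nu$ is a translation invariant probability measure, then*
$$\nu(h)-e_0\ \ge\ (\ell+r)^{-d}\,\nu(\gamma_\Lambda).$$

*Proof.* Let $\Gamma$ be a cube of side $n(\ell+r)$, and let $\mathcal H_\Gamma$ be the sum of the terms $\tau_xh$ supported in $\Gamma$. Extending a configuration periodically and averaging over translations shows that $\mathcal H_\Gamma\ge e_0|\Gamma|-O(n^{d-1})$ everywhere.

No term $\tau_xh$ meets two translates of $\Lambda$ by $(\ell+r)\mathbb Z^d$. We may therefore minimize simultaneously in all such translates $\Lambda'$ whose $r$-neighbourhood lies in $\Gamma$. This gives
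$$\mathcal H_\Gamma-\sum_{\Lambda'}\gamma_{\Lambda'}\ \ge\ e_0|\Gamma|-O(n^{d-1}).$$
Integrate against $\nu$, divide by $|\Gamma|$, and let $n\to\infty$. ∎

### 1.2 The linearized theory

Let $M_\Lambda(\sigma)$ be the Riemannian Hessian of $\mathcal H$ with respect to the spins in $\Lambda$. It is the compression to $T_\Lambda$ of an operator $M(\sigma)$ of finite range, bounded uniformly in $\sigma$. If $\mu\in\mathcal G$, Lemma 2 gives $\gamma_\Lambda=0$ almost surely, and hence $M_\Lambda\ge0$.

For any real symmetric $M\ge0$ on $T_\Lambda$, define
$$N=iM^{1/2}\Omega M^{1/2},\qquad E(M)=\tfrac14\operatorname{tr}M+\tfrac14\operatorname{tr}|N| .\tag{2}$$
The matrix $N$ is Hermitian and $\bar N=-N$. Its eigenvalues $\pm\lambda_j$ give the spin-wave frequencies $\lambda_j\ge0$. Thus $\frac14\operatorname{tr}|N|=\frac12\sum_j\lambda_j$ is the zero-point energy, while $\frac14\operatorname{tr}M$ reflects the ordering used in $Q$. The function $E$ is continuous.

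Suppose $M>0$, and let $y$ be canonical variables with $[y_a,y_b]=i\Omega_{ab}$. The ground state of $\frac12y\cdot My$ is Gaussian, with the pure 2-point function
$$\omega=\tfrac12(G+i\Omega),\qquad G=M^{-1/2}|N|M^{-1/2}.\tag{3}$$
If $\Pi$ is the positive spectral projection of $N$, then
$$\Pi+\bar\Pi=1,\qquad i\omega\Omega=M^{-1/2}\Pi M^{1/2},\qquad E(M)=\tfrac14\operatorname{tr}M(1+G).\tag{4}$$
So $i\omega\Omega$ extracts the positive frequency part of a tangent vector.

**Lemma 3.** *For $\mu\in\mathcal G$, the limit $\mathcal E(\mu)=\lim|\Lambda|^{-1}\mu(E(M_\Lambda))$ along growing cubes exists, and*
$$\mathcal E(\mu)=\tfrac14\mu(\operatorname{tr}M_{00})+\tfrac12\int\lambda\,d\varrho_\mu(\lambda).\tag{5}$$
*Here $\varrho_\mu$ is the compactly supported probability measure on $[0,\infty)$ with*
$$\int\lambda^{2n}\,d\varrho_\mu=\tfrac12\mu\big(\operatorname{tr}[(\Omega^TM\Omega M)^n]_{00}\big).$$

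*Proof.* For $N$ built from $M_\Lambda$ we have $\operatorname{tr}N^{2n}=\operatorname{tr}(\Omega^TM_\Lambda\Omega M_\Lambda)^n$. Since $M$ has finite range, this is a sum of translates of one local function, up to a boundary term. The even moments of the averaged frequency distribution therefore converge. The frequencies are uniformly bounded, so Weierstrass' theorem gives weak convergence. ∎

### 1.3 Statement of the results

We call $\mu\in\mathcal G$ *selected* if it minimizes $\mathcal E$ on $\mathcal G$.

**Theorem 4 (spin-wave theory).** *Selected measures exist, and as $S\to\infty$,*
$$e_S=e_0+\hbar\min_{\mathcal G}\mathcal E+o(\hbar).$$
*If $\rho_n$ are translation invariant states with spins $S_n\to\infty$ and $\nu_{\rho_n}(h)\le e_{S_n}+o(\hbar_n)$, then every weak limit point of $\nu_{\rho_n}$ is selected.*

We write $\sigma^{(1)},\sigma^{(2)},\sigma^{(3)}$ for the components of a spin.

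**Theorem 5 (long-range order).** *Let $d\ge2$ and $h=-\sum_{i=1}^d\sigma_0\cdot K_i\sigma_{e_i}$, where the real symmetric matrices $K_i\ge0$ annihilate the second axis. Let $m:\mathbb S^2\to\mathbb R^k$ be a polynomial which is even in $\sigma^{(2)}$, and let $V\subset\mathbb R^k$ be finite. Assume that every selected measure is concentrated on configurations for which $m(\sigma_x)$ is independent of $x$ and lies in $V$.*

*Then for each $\varepsilon>0$ there are $S_0$ and $C$ with the following property. Let $S\ge S_0$ and $CS^{-1}\log S\le\beta\le\infty$. Let $\rho$ be a limit point of the Gibbs states of $H$ at inverse temperature $\beta$ on $(\mathbb Z/L\mathbb Z)^d$, as $L\to\infty$ along multiples of $4$. Then, for all $x,y$,*
$$\nu_\rho\big(m(\sigma_x)\text{ and }m(\sigma_y)\text{ are within }\varepsilon\text{ of the same point of }V\big)\ \ge\ 1-\varepsilon .$$

For $\beta=\infty$, the Gibbs state is the normalized projection onto the ground states.

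## 2. Wick ordering adapted to the background

The following table relates our objects to those of [8].

| field theory | spin system |
|---|---|
| solution $\phi$ | classical ground state $\sigma$ |
| linearized field equation | Hessian $M(\sigma)$ |
| pure Hadamard 2-point function $\omega_\phi$ | 2-point function $\omega_\sigma$ of $M_\Lambda(\sigma)+\epsilon$ |
| wave-front bounds on $\delta^n\omega_\phi/\delta\phi^n$ | smooth dependence on finitely many spins |

**Remark 1.** Let $\omega_\sigma=\frac12(G_\sigma+i\Omega)$ be any smooth local assignment. Put $\Delta_\omega f=\frac14\operatorname{tr}((1+G)\nabla^2f)$ and $Q_\omega(f)=Q(f-\hbar\Delta_\omega f)$. Then (1) and the Leibniz rule give
$$Q_\omega(f)Q_\omega(g)=Q_\omega(fg+\hbar\,\nabla f\cdot\omega\nabla g)+O(\hbar^2).$$
This is the first order of the equivalence between Wick products in [8, Secs. 1.3 and 4.1]. Rewriting the Hamiltonian in the $\omega$-ordering produces the term $\hbar\Delta_\omega\mathcal H$. By (4), this is the spin-wave energy when $\omega$ is the ground state of the linearized theory. The next proposition turns this observation into an inequality.

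### 2.1 The lower bound

**Proposition 6.** *For every cube $\Lambda$ and every $\delta>0$, there are smooth local functions $u,w$ and a constant $C$, all independent of $S$, such that:*

1. *$0\le u\le\gamma_\Lambda$;*
2. *$Q(u)\ge\hbar Q(w)-C\hbar^2$;*
3. *$w\ge E(M_\Lambda)-\delta$ on $Z=\{\gamma_\Lambda=0\}$.*

*Proof.* Everything below depends only on the spins within distance $r$ of $\Lambda$, so we work on a compact manifold. Let $v$ be the gradient of $\mathcal H$ with respect to the spins in $\Lambda$, and write $M=M_\Lambda$. On $Z$ we have $v=0$ and $M\ge0$.

Fix $\epsilon\in(0,1)$ and put $M_\epsilon=M+\epsilon$. On a neighbourhood $U$ of $Z$ we have $M_\epsilon\ge\epsilon/2$. There, let $N$, $\Pi$ and $\omega_\sigma$ be the objects (2)–(4) associated with $M_\epsilon$. Since $N$ is invertible, they depend smoothly on $\sigma$.

*The displacement.* Put $\xi=M_\epsilon^{-1}v$. Move the spins in $\Lambda$ for unit time along the geodesic with initial velocity $-\xi$. By Taylor's formula, this lowers $\mathcal H$ by
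$$v\cdot\xi-\tfrac12\xi\cdot M\xi+O(|\xi|^3)=\tfrac12\xi\cdot M_\epsilon\xi+\tfrac\epsilon2|\xi|^2+O(|\xi|^3).$$
Since $\xi$ vanishes on $Z$, we can shrink $U$ so that the second term dominates the remainder. Then
$$\gamma_\Lambda\ge\tfrac12\xi\cdot M_\epsilon\xi\quad\text{on }U.\tag{6}$$

*The annihilators.* Choose a smooth function $0\le\chi\le1$, supported in $U$ and equal to $1$ near $Z$. Take the positive frequency part of the displacement:
$$A=\chi\,M_\epsilon^{1/2}(i\omega_\sigma\Omega)\,\xi=\chi\,\Pi M_\epsilon^{-1/2}v .$$
Embedding $T_\Lambda$ in $\mathbb R^{3|\Lambda|}$, we regard $A$ as a finite family of smooth complex functions $A_j$. Define
$$u=\sum_j|A_j|^2,\qquad w=\sum_j\nabla\bar A_j\cdot\bar\omega_0\nabla A_j .$$
The vector $M_\epsilon^{-1/2}v$ is real and $\Pi+\bar\Pi=1$. Hence $u=\frac12\chi^2\,\xi\cdot M_\epsilon\xi$, and (6) gives claim 1. By (1),
$$0\le\sum_jQ(A_j)^*Q(A_j)=Q(u)-\hbar Q(w)+O(\hbar^2),$$
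which is claim 2.

*The value of $w$ on $Z$.* The function $w$ is a sum over sites of non-negative terms, and we discard the sites outside $\Lambda$. At a point of $Z$ we have $v=0$, so the derivatives of $\chi$, $\Pi$ and $M_\epsilon^{-1/2}$ do not contribute. The derivative of $A$ along $T_\Lambda$ is therefore
$$B=\Pi M_\epsilon^{-1/2}M=\Pi M_\epsilon^{1/2}-\epsilon\,\Pi M_\epsilon^{-1/2}.$$
The last term has norm at most $\sqrt\epsilon$, because $M\ge0$. Consequently,
$$w\ \ge\ \operatorname{tr}(B\omega_0B^*)\ \ge\ \tfrac12\operatorname{tr}\big(\Pi(M_\epsilon+N)\big)-C_\Lambda\sqrt\epsilon .$$
Now $\operatorname{tr}\Pi M_\epsilon=\frac12\operatorname{tr}M_\epsilon$, since $M_\epsilon$ is real and symmetric, and $\operatorname{tr}\Pi N=\frac12\operatorname{tr}|N|$. The right-hand side thus equals $E(M_\epsilon)-C_\Lambda\sqrt\epsilon$. Uniform continuity of $E$ on bounded sets gives claim 3 for small $\epsilon$. ∎

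Completing a square and keeping the commutator is also the mechanism of Melin's inequality [19]. Here the square is controlled by $\gamma_\Lambda$, so Lemma 2 allows us to sum over infinitely many boxes at no classical cost.

### 2.2 The upper bound

**Proposition 7.** *For every $\mu\in\mathcal G$, we have $\limsup_{S\to\infty}(e_S-e_0)/\hbar\le\mathcal E(\mu)$.*

*Proof.* Fix a cube $\Lambda$ of side $\ell$ and $\delta>0$. Choose an oriented orthonormal frame of $T_\sigma\mathbb S^2$, as a Borel function of $\sigma\in\mathbb S^2$. In these frames, the matrices $M_\Lambda\ge0$ lie in a compact set.

For a unit vector $\varphi$ in the Fock space with one mode per site of $\Lambda$, put $G_\varphi=2\operatorname{Re}\langle\varphi,yy^T\varphi\rangle$. Given $M\ge0$, take the Gaussian state (3) of $M+\epsilon$ with $\epsilon$ small. Truncate it at a large particle number and normalize. This gives a finite-particle vector $\varphi$ of even parity with
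$$\tfrac14\operatorname{tr}M(1+G_\varphi)<E(M)+\delta.\tag{7}$$
The inequality persists near $M$. By compactness, finitely many vectors $\varphi$ suffice for all $M$.

For large $S$, regard $\varphi$ as a spin state, by identifying occupation number $n$ at $x$ with the eigenvector of $\sigma_x\cdot\mathbf S_x$ of eigenvalue $S-n$. Write the variables of its Husimi measure as $\exp_{\sigma_x}\xi_x$, with stereographic coordinates $\alpha_x/\sqrt{2S}$. Its density in $\alpha$ is
$$\prod_x\frac{2S+1}{2S\pi}\Big(1+\frac{|\alpha_x|^2}{2S}\Big)^{-2S-2}\ \Big|\sum_n\varphi_n\prod_x\binom{2S}{n_x}^{1/2}\Big(\frac{\bar\alpha_x}{\sqrt{2S}}\Big)^{n_x}\Big|^2 .$$
This density is even, and it converges pointwise to the bosonic Husimi density of $\varphi$. For every fixed $k$ and $2S\ge k$, it is dominated by a fixed polynomial times $\prod_x(1+|\alpha_x|^2/k)^{-k}$. Since $|\xi_x|=2\arctan(|\alpha_x|/\sqrt{2S})$, dominated convergence gives
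$$\langle\xi\rangle=0,\qquad\langle\xi\xi^T\rangle=\tfrac\hbar2(1+G_\varphi)+o(\hbar),\qquad\langle|\xi|^3\rangle=O(\hbar^{3/2}).\tag{8}$$
By rotation invariance, the errors are uniform in $\sigma$.

Now tile $\mathbb Z^d$ by translates of $\Lambda$ and sample $\sigma$ from $\mu$. In every tile use the first vector on our finite list which satisfies (7) for the Hessian of that tile. Take the tensor product, average over $\mu$, and then average over the $\ell^d$ shifts of the tiling. The result is a translation invariant state $\rho$.

Expand $h$ around $\sigma$. The linear terms have mean zero by (8). So do the quadratic terms joining different tiles, by independence. Using the invariance of $\mu$ to collect the remaining terms tile by tile, we find
$$\nu_\rho(h)=e_0+\frac{\hbar}{4|\Lambda|}\,\mu\big(\operatorname{tr}M_\Lambda(1+G_\varphi)\big)+o(\hbar)\le e_0+\hbar\,\frac{\mu(E(M_\Lambda))+\delta}{|\Lambda|}+o(\hbar).$$
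Let $S\to\infty$, and then $\ell\to\infty$. ∎

### 2.3 Proof of Theorem 4

Let $\rho_n$ be as in the theorem, and suppose that $\nu_n=\nu_{\rho_n}$ converges weakly to $\mu$. Such subsequences exist because $X$ is compact. Proposition 7 gives $\nu_n(h)\to e_0$, so $\mu\in\mathcal G$. Lemma 2 and Proposition 6 give
$$\nu_n(h)-e_0\ \ge\ \frac{\nu_n(u)}{(\ell+r)^d}\ \ge\ \frac{\hbar_n\nu_n(w)-C\hbar_n^2}{(\ell+r)^d}.$$
Since $w$ is continuous and $\mu(Z)=1$,
$$\liminf_n\frac{\nu_n(h)-e_0}{\hbar_n}\ \ge\ \frac{\mu(E(M_\Lambda))-\delta}{(\ell+r)^d}.$$
As $\ell\to\infty$, the right-hand side tends to $\mathcal E(\mu)$. By Proposition 7, the corresponding upper limit is at most $\inf_{\mathcal G}\mathcal E$. Hence $\mu$ is selected and the quotient converges to $\min_{\mathcal G}\mathcal E$. Applying this to exact minimizers, along an arbitrary sequence of spins, gives the expansion of $e_S$. ∎

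## 3. From selection to long-range order

In this chapter the hypotheses of Theorem 5 are in force. We may assume that $2\varepsilon$ is smaller than the distance between any two points of $V$.

A *block* is a translate of $\{0,1\}^d$. For a block $p$, write $m_x=m(\sigma_x)$ and define
$$b_p=\sum_{x\in p}\prod_{v\in V}|m_x-v|^2+\sum_{x,y\in p}|m_x-m_y|^2 .$$
Every selected measure gives $b_p$ mean zero. Choose $\delta>0$ so that $b_p<\delta$ forces all $m_x$, $x\in p$, to lie within $\varepsilon$ of one point of $V$. In that case we call $p$ *good*, and otherwise *bad*. Overlapping good blocks determine the same point of $V$.

Let $H_L$ be the Hamiltonian on the torus and $E_L$ its lowest eigenvalue. Let $\mathcal P$ be a partition of the torus into $(L/2)^d$ blocks, and put
$$F=\sum_{p\in\mathcal P}Q(b_p).$$

### 3.1 An exponential bound

**Lemma 8.** *There are $\eta>0$ and $S_1$ such that the following holds for $S\ge S_1$ and $L\ge L_0(S)$. Every state with $\rho(H_L)\le E_L+2\eta L^d/\hbar$ satisfies $\rho(F)\le\frac\delta2|\mathcal P|$.*

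*Proof.* Otherwise there are $\eta_n\to0$ and $S_n\to\infty$ such that, for each $n$, counterexamples exist on arbitrarily large tori. Average them over translations and take a limit point as $L\to\infty$. This gives translation invariant states $\rho_n$ with
$$\nu_{\rho_n}(h)\le e_{S_n}+2\eta_n\hbar_n,\qquad\nu_{\rho_n}(b_p)\ge2^{-d-1}\delta .$$
A limit point of their Husimi measures is selected by Theorem 4, but gives $b_p$ a positive mean. This is a contradiction. ∎

The next lemma plays the role of the exponential localization of Fröhlich and Lieb [14]. Its proof uses weights in the manner of Agmon [1].

**Lemma 9.** *For every $\kappa>0$ there are $S_0$ and $C$ such that, for $S\ge S_0$, $\beta\ge CS^{-1}\log S$ and $L\ge L_0(S)$, the Husimi measure $\nu$ of the Gibbs state satisfies*
$$\nu(\text{all blocks of }\mathcal P\text{ are bad})\le\kappa^{|\mathcal P|}.$$

*Proof.* Fix $a$ with $2e^{-a\delta/2}\le\kappa/2$. Let $\Psi$ be a normalized eigenvector of $H_L$ with eigenvalue $E\le E_L+\eta L^d/\hbar$. For $0\le s\le a$, put $\psi_s=e^{sF/2}\Psi$. Then
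$$\operatorname{Re}\big\langle\psi_s,e^{sF/2}H_Le^{-sF/2}\psi_s\big\rangle=E\|\psi_s\|^2 .$$
The Hermitian part of the conjugated Hamiltonian is $\cosh(\frac s2\operatorname{ad}F)H_L$.

Consider one term $Q(\tau_xh)$. The summands of $F$ commute with each other, so only the boundedly many blocks which meet its support contribute. Let $B$ be the sum of their operators $Q(b_p)$. Applying (1) twice gives
$$\big\|[B,[B,Q(\tau_xh)]]\big\|=O(\hbar^2).$$
The power series of $\cosh$ now shows that $\|\cosh(\frac s2\operatorname{ad}F)H_L-H_L\|\le C_aL^d$.

The normalized state $\psi_s$ therefore has energy at most $E+C_aL^d$. For large $S$, Lemma 8 applies to it and yields
$$\frac d{ds}\log\langle\Psi,e^{sF}\Psi\rangle\le\tfrac\delta2|\mathcal P|,\qquad\text{hence}\qquad\langle\Psi,e^{aF}\Psi\rangle\le e^{a\delta|\mathcal P|/2}.$$

By (1) and the exponential series, $\|Q(e^{ab_p})-e^{aQ(b_p)}\|\to0$ as $S\to\infty$. Since $e^{aQ(b_p)}\ge1$, for large $S$ we have
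$$Q(1_{\{p\text{ bad}\}})\le e^{-a\delta}Q(e^{ab_p})\le2e^{-a\delta}e^{aQ(b_p)}.$$
These are inequalities between positive operators on disjoint blocks, so we may take their tensor product. In the state $\Psi$, the probability that all blocks of $\mathcal P$ are bad is thus at most
$$(2e^{-a\delta/2})^{|\mathcal P|}\le(\kappa/2)^{|\mathcal P|}.$$

The remaining eigenvectors have total Gibbs weight at most $(2S+1)^{L^d}e^{-\beta\eta L^d/\hbar}$. For $C=4/\eta$ and $S\ge2$, this is at most $S^{-L^d}$. Taking $S\ge2/\kappa$ completes the proof. ∎

### 3.2 Proof of Theorem 5

Let $\theta$ be a reflection of the torus in a pair of planes bisecting bonds. In the standard basis, $S^{(1)}$ and $S^{(3)}$ are real matrices. Since $K_i\ge0$, the Hamiltonian has the form
$$H_L=H_++\theta H_+-\sum_jC_j\,\theta C_j,$$
with real matrices $H_+,C_j$ acting on one half of the torus. By [13], the Gibbs state satisfies $\rho(A\,\theta A)\ge0$ for every real matrix $A$ on that half. This includes $\beta=\infty$, by taking a limit.

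Complex conjugation maps the coherent projection at $\sigma$ to the one with $\sigma^{(2)}$ reversed. Hence $Q(f)$ is real whenever $f$ is a real function of the variables $m_x$. It follows that their law under the Husimi measure is reflection positive. The use of coherent states in this way is due to [4].

The event that a block is bad is invariant under the reflections of the block. For such an event, the chessboard estimate [13, Thm. 4.1] states that, for $\Gamma\subset\mathcal P$,
$$\nu(\text{all blocks of }\Gamma\text{ are bad})\le\nu(\text{all blocks of }\mathcal P\text{ are bad})^{|\Gamma|/|\mathcal P|}.$$
An arbitrary finite set $\Gamma$ of blocks has at least $2^{-d}|\Gamma|$ elements in one of the $2^d$ translates of $\mathcal P$. By Lemma 9, and after passing to the limit $L\to\infty$,
$$\nu_\rho(\text{all blocks of }\Gamma\text{ are bad})\le\kappa^{2^{-d}|\Gamma|}.\tag{9}$$

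We conclude with the usual Peierls argument. Index the blocks by $\mathbb Z^d$, and choose blocks containing $x$ and $y$. Suppose they are not joined by a path of good blocks. Then one of them is bad, or they are separated by a set of bad blocks which is connected when diagonal steps are allowed [22].

For small $\kappa$, (9) excludes infinite connected bad sets almost surely. A finite separating set surrounds one of the two blocks, and there are at most $C_d^n$ such sets of size $n$ around each. The total probability is therefore at most
$$2\sum_{n\ge1}\big(C_d\,\kappa^{2^{-d}}\big)^n,$$
which is less than $\varepsilon$ for small $\kappa$. Along a path of good blocks, the point of $V$ does not change. ∎

## 4. Examples

In all examples the classical ground states are planar. The Hessian splits as $M=D\oplus D'$ into an in-plane and a normal part, and $\Omega$ exchanges the two. The squared frequencies are therefore given by $DD'$. If both operators are Fourier multipliers, (5) becomes
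$$\mathcal E=\int\Big[\tfrac14\big(D(k)+D'(k)\big)+\tfrac12\sqrt{D(k)D'(k)}\Big]dk,\tag{10}$$
where $dk$ is the normalized measure on $[-\pi,\pi]^d$. For a general $\mu\in\mathcal G$, this expression is averaged over $\mu$. We write $c_i=\cos k_i$.

### 4.1 Heisenberg antiferromagnets

Consider couplings $J_z\,\sigma_x\cdot\sigma_{x+z}$ and a planar ground state in which $t_z=\sigma_x\cdot\sigma_{x+z}$ is independent of $x$. Expansion to second order gives
$$D(k)=-\sum_zJ_zt_z(1-\cos k\cdot z),\qquad D'(k)=\sum_zJ_z(\cos k\cdot z-t_z),\tag{11}$$
where the sums include both $z$ and $-z$.

**Corollary 10 (Anderson's formula).** *The ground state energy per site of $\sum_{\langle xy\rangle}\mathbf S_x\cdot\mathbf S_y$ on $\mathbb Z^d$ is*
$$-dS(S+1)+dS\int\sqrt{1-c(k)^2}\,dk+o(S),\qquad c(k)=\frac1d\sum_ic_i .$$

*Proof.* The classical ground states are the Néel configurations, with $e_0=-d$ and $t_z=-1$. By (11), $D=2d(1-c)$ and $D'=2d(1+c)$. Apply (10) and Theorem 4. ∎

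Next take $d=2$, with nearest-neighbour coupling $J_1>0$ and diagonal coupling $J_2>J_1/2$. The following statement is the selection predicted in [7, 15, 21].

**Corollary 11.** *In translation invariant ground states of the $J_1$–$J_2$ model, for all fixed $x\ne y$,*
$$S^{-4}\big\langle(\mathbf S_x\cdot\mathbf S_y)^2\big\rangle\to1\qquad(S\to\infty).$$

*Proof.* Label the corners of a plaquette cyclically by $1,\dots,4$. Its share of the energy is
$$\tfrac{J_1}4|\sigma_1+\sigma_2+\sigma_3+\sigma_4|^2+\big(J_2-\tfrac{J_1}2\big)(\sigma_1\cdot\sigma_3+\sigma_2\cdot\sigma_4)-J_1 .$$
The classical ground states therefore consist of two Néel sublattices, with an arbitrary value of $t=\sigma_0\cdot\sigma_{e_1}=-\sigma_0\cdot\sigma_{e_2}$. By (11),
$$D=4J_2(1-c_1c_2)+2J_1t(c_1-c_2),\qquad D'=4J_2(1+c_1c_2)+2J_1(c_1+c_2).$$
Thus (10) is an even, strictly concave function of $t\in[-1,1]$. Its minimizers are $t=\pm1$, for which all spins are collinear. Theorem 4 and (1) give the claim. ∎

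### 4.2 The compass model

The compass model on $\mathbb Z^2$ is
$$H=-\sum_x\big(S^{(1)}_xS^{(1)}_{x+e_1}+S^{(3)}_xS^{(3)}_{x+e_2}\big).$$
It is invariant under the simultaneous exchange of the two lattice axes and the two spin axes. This symmetry reverses the sign of $m=(\sigma^{(1)})^2-(\sigma^{(3)})^2$, whose quantization is [18]
$$\hat m_x=\frac{(S_x^{(1)})^2-(S_x^{(3)})^2}{(S+1)(S+\frac32)}.$$

**Corollary 12.** *For each $\varepsilon>0$ there are $S_0$ and $C$ such that the states $\rho$ of Theorem 5 satisfy*
$$\rho(\hat m_x)=0,\qquad\rho(\hat m_x\hat m_y)\ge1-\varepsilon\quad\text{for all }x\ne y .$$

*Proof.* For translation invariant measures, $h$ has the same mean as
$$\tfrac12\big(\sigma_0^{(1)}-\sigma_{e_1}^{(1)}\big)^2+\tfrac12\big(\sigma_0^{(3)}-\sigma_{e_2}^{(3)}\big)^2+\big(\sigma_0^{(2)}\big)^2-1 .$$
In a classical ground state, $\sigma^{(2)}=0$, the component $\sigma^{(1)}$ is constant along rows, and $\sigma^{(3)}$ is constant along columns. Hence $q=(\sigma_x^{(1)})^2=1-(\sigma_x^{(3)})^2$ is independent of $x$.

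The signs of the rows and columns drop out of the Hessian if we multiply the frame at each site by the product of its two signs. We obtain
$$D=2(1-q)(1-c_1)+2q(1-c_2),\qquad D'=2,$$
and therefore
$$\mathcal E(q)=1+\int\sqrt{(1-q)(1-c_1)+q(1-c_2)}\,dk .$$
This function is strictly concave and invariant under $q\mapsto1-q$. Its minimizers are $q=0$ and $q=1$. Theorem 5 applies with $V=\{\pm1\}$ and gives the bound on the correlations. The mean vanishes by symmetry. ∎

### 4.3 The 120° model

Let $\theta_i=2\pi i/3$ and $n_i=(\cos\theta_i,0,\sin\theta_i)$ for $i=1,2,3$. The 120° model on $\mathbb Z^3$ is
$$H=-\sum_x\sum_{i=1}^3(n_i\cdot\mathbf S_x)(n_i\cdot\mathbf S_{x+e_i}).$$
For translation invariant measures, $h$ has the same mean as
$$\tfrac12\sum_i\big(n_i\cdot(\sigma_0-\sigma_{e_i})\big)^2+\tfrac32\big(\sigma_0^{(2)}\big)^2-\tfrac32 .\tag{12}$$
A classical ground state thus has $\sigma_x=(\cos\phi_x,0,\sin\phi_x)$. Along a bond in direction $i$, the angle is either unchanged or reflected by $R_i:\phi\mapsto2\theta_i-\phi$. The following description is the one used in [3], and we include its short proof.

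**Lemma 13.** *For each such configuration there are an index $i$ and an angle $\phi$ such that $\phi_x$ is constant on every plane $x_i=\mathrm{const}$, with value $\phi$ or $R_i\phi$.*

*Proof.* All angles lie in one orbit of the group of order six generated by the $R_i$.

If the orbit has six points, each bond in direction $i$ has a unique label $1$ or $R_i$. Since $R_iR_j\ne R_jR_i$, opposite bonds of a plaquette have the same label, and reflections cannot occur in both of its directions. The labels are thus constant on planes, and reflections occur in at most one direction.

Otherwise the orbit has three points, one fixed by each $R_i$. Say that a site has type $i$ if its angle is fixed by $R_i$. The sites of type $i$ form whole lines in direction $i$. Suppose all three types occur, on the lines $(\cdot,b,c)$, $(a',\cdot,c')$ and $(a'',b'',\cdot)$. Whatever the type of the site $(a',b'',c)$, its line would meet a line of another type, which is impossible. So at most two types occur, say $1$ and $2$. They cannot share a plane $x_3=\mathrm{const}$, and their angles are exchanged by $R_3$. ∎

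**Corollary 14.** *The selected measures of the 120° model are concentrated on the six constant configurations $\pm n_i$. For each $\varepsilon>0$ there are $S_0$ and $C$ such that the states $\rho$ of Theorem 5 satisfy*
$$\rho(\mathbf S_x)=0,\qquad\rho(\mathbf S_x\cdot\mathbf S_y)\ge(1-\varepsilon)S^2\quad\text{for all }x,y .$$

*Proof.* By (12), $D'=3$ and $D_{00}=3$. Hence (5) reads
$$\mathcal E(\mu)=\tfrac32+\tfrac{\sqrt3}2\,\mu\big((\sqrt D)_{00}\big).$$
Since $\sqrt\lambda$ is a positive multiple of $\int_0^\infty(1-e^{-t\lambda})t^{-3/2}dt$, it suffices to maximize $(e^{-tD})_{00}$ for every $t>0$.

Take a configuration as in Lemma 13, say with $i=3$, and put $q_j=\sin^2(\phi-\theta_j)$. The reflection $R_3$ exchanges $q_1$ and $q_2$, and changes the sign of $\sin(\phi-\theta_3)$. We remove this sign by reversing the frames in the reflected planes. After Fourier transformation in the first two directions,
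$$D=-q_3\Delta+W(x_3).$$
Here $\Delta$ is the Laplacian on $\mathbb Z$. Depending on the plane, $W$ equals $2q_1(1-c_1)+2q_2(1-c_2)$, or the same expression with $q_1$ and $q_2$ exchanged.

Let $Y_s$ be the random walk with generator $q_3\Delta$, started at $0$. The Feynman–Kac formula and Jensen's inequality give
$$\begin{aligned}(e^{-tD})_{00}&=\int\mathbb E\Big[e^{-\int_0^tW(Y_s)ds};\,Y_t=0\Big]dk_1dk_2\\&\le\int\mathbb E\Big[\frac1t\int_0^te^{-tW(Y_s)}ds;\,Y_t=0\Big]dk_1dk_2=\prod_{j=1}^3\Phi(tq_j),\end{aligned}\tag{13}$$
where $\Phi(s)=\int e^{-2s(1-\cos k)}dk$. By Lemma 15 in the Appendix, the product is maximal exactly when $\phi\in\frac\pi3\mathbb Z$.

For such $\phi$, constant configurations give equality in (13). A non-constant one has $q_3=\frac34$ and $\{q_1,q_2\}=\{0,\frac34\}$. The walk then visits both kinds of planes and returns to $0$ with positive probability, so Jensen's inequality is strict. This proves the first assertion.

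Theorem 5 now applies with $m=(\sigma^{(1)},\sigma^{(3)})$ and gives the bound on the correlations. The means of $S^{(1)}_x$ and $S^{(3)}_x$ vanish by invariance under a rotation through $\pi$ about the second axis. The mean of $S^{(2)}_x$ vanishes because $H$ is real. ∎

## Conclusions and outlook

We have shown that spin-wave theory gives the first quantum correction to the ground state energy of any translation invariant spin system of finite range, and that this correction determines which classical states survive. We let the 2-point function vary with the classical background, as in [8]. Only the first order in $\hbar$ of the Toeplitz product was needed. For two standard models with a continuous accidental degeneracy, the selection leads to symmetry breaking in the ground state at fixed large spin.

Several questions remain open.

- Theorem 4 gives no rate of convergence, so $S_0$ is not explicit and nothing is claimed for $S=\frac12$.
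- Theorem 5 needs reflection positivity. For the $J_1$–$J_2$ model we obtain collinearity at every fixed distance as $S\to\infty$, but not long-range order at fixed $S$.
- Our temperatures satisfy $T\lesssim S/\log S$. The range between these and the temperatures $T\gg S^{3/2}$ of [4] is not covered.
- If the zero-point energy itself leaves an accidental degeneracy, the choice must be made at a higher order. One would then need to carry the adapted Wick product beyond (1) and to control its dependence on the regulator $\epsilon$.

## Appendix A. An inequality for return probabilities

The analogous minimization for the classical free energy was carried out in [3].

**Lemma 15.** *Let $q_j=\sin^2(\phi-\theta_j)$ and $t>0$. Then $\prod_{j=1}^3\Phi(tq_j)$ is maximal precisely when $\phi\in\frac\pi3\mathbb Z$.*

*Proof.* We have $\Phi(s)=e^{-2s}I_0(2s)$, where $I_\nu$ denotes the modified Bessel function. We first show that $f=\log\Phi$ satisfies $f'''<0$ on $(0,\infty)$. This is the known strict concavity of $y=I_1/I_0$, since $f'''(s)=8y''(2s)$.

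The function $y$ solves $y'=1-y/x-y^2$ and has the expansion $x/2-x^3/16+O(x^5)$. So $y''<0$ for small $x>0$. Suppose $y''$ had a first positive zero. There we would have $y'''\ge0$, and also $y'<y/x$ by concavity up to that point. But differentiating the equation twice gives, at that point,
$$y'''=\frac2{x^2}\Big(y'-\frac yx\Big)-2(y')^2<0,$$
a contradiction.

Next, $\sum_jq_j=\frac32$ and $\sum_jq_j^2=\frac98$. The $q_j$ are therefore the roots of $q(q-\frac34)^2=P$, where $P=q_1q_2q_3\in[0,\frac1{16}]$. In the interior of this interval the roots are distinct, and
$$\frac d{dP}\sum_jf(tq_j)=\sum_j\frac{t\,f'(tq_j)}{\prod_{l\ne j}(q_j-q_l)} .$$
The right-hand side is a second divided difference of $q\mapsto tf'(tq)$. It equals $\frac12t^3f'''(t\zeta)$ for some $\zeta>0$, and is thus negative. The maximum is attained exactly at $P=0$, that is, for $\phi\in\frac\pi3\mathbb Z$. ∎
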